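# The exact order of approximability of bounded-degree Max-Cut

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the best polynomial-time approximation ratio for Max-Cut on graphs of maximum degree $d$ is
$$\alpha_{\rm GW}+\Theta\!\left(\frac1{d\sqrt{\log\log d}}\right).$$
The algorithm rounds the degree-4 sum-of-squares relaxation and applies to weighted Max-2Lin. The matching hardness is a randomized reduction from Unique Games and applies to simple unweighted graphs. In particular, a gain of order $1/d$ over Goemans–Williamson is Unique-Games-hard.

## 1. Introduction

A Max-2Lin instance consists of constraints $x_ix_j=b_{ij}\in\{\pm1\}$ with weights $w_{ij}>0$. Max-Cut is the case $b_{ij}=-1$. The *degree* is the largest number of constraints containing one variable. Put
$$\mathrm{sdp}(r)=\frac{1+r}2,\qquad \mathrm{gw}(r)=\frac12+\frac{\arcsin r}\pi .$$
The ratio $\mathrm{gw}/\mathrm{sdp}$ has a unique minimizer $\rho_*\approx0.689$, with value $\alpha=\alpha_{\rm GW}\approx0.878$. Hyperplane rounding achieves the ratio $\alpha$ [GW], and for unbounded degree any better constant is Unique-Games-hard [KKMO, MOO].

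Feige, Karpinski and Langberg showed that one can beat $\alpha$ at degree $d$. Raghavendra asked for the optimal gain (see [B+] for the history). The known bounds are as follows.

| Source | Achievable gain | Limit under Unique Games |
|---|---|---|
| Trevisan [Tre], with [KKMO] | | $O(1/\sqrt d)$ |
| Feige, Karpinski, Langberg [FKL] | $\Omega(1/d^4)$ | |
| Florén [Flo] | $\Omega(1/d^3)$ | |
| Hsieh, Kothari [HK] | $\Omega(1/(d^2\log d))$ | |
| Buhai et al. [B+], October 2026 | $\Omega(1/(d\log d))$ | $O(\log^2d/d)$ |

We improve both bounds of [B+] and determine the order exactly. Throughout,
$$\gamma=\frac1{d\sqrt{\log\log d}} .$$

**Theorem 1.** There are an absolute constant $c>0$ and a randomized algorithm that, on every weighted Max-2Lin instance of degree at most $d$, where $d\ge3$, returns an assignment of expected value at least $(\alpha+c\gamma)\,\mathrm{OPT}$. Its running time is polynomial in the input size, with exponent independent of $d$.

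**Theorem 2.** There is an absolute constant $C$ such that, for every sufficiently large fixed $d$, approximating Max-Cut within $\alpha+C\gamma$ on simple unweighted graphs of degree at most $d$ is Unique-Games-hard under randomized polynomial-time reductions.

Thus the formula in the abstract holds under the Unique Games Conjecture [Kho] and $\mathsf{NP}\not\subseteq\mathsf{BPP}$. A proof of the conjecture has been announced [OAI]; given that proof, only the second assumption remains. Max 2-SAT admits a gain of $\Omega(1/d)$ over its own threshold [Gho], so bounded degree helps asymptotically less for Max-Cut.

### Where the double logarithm comes from

A vertex near the rounding hyperplane can profit by following the vote of its neighbours. We show that the gain is governed by the variance of this vote. Up to constants, that variance is $\sum_{t\text{ odd}}t^{-3/2}m_t$. Here $m_t\ge0$ is the average entry of the $t$-th entrywise power of a correlation matrix attached to the vertex. Independent neighbours give $m_t=1/d$. Suppressing the odd moments up to order $T$ leaves variance about $1/(d\sqrt T)$.

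The analyses in [HK, B+] use triangle inequalities to show $T=O(\log d)$. We use the fact that the matrix is the correlation matrix of *biased* bits, which have a nonzero third moment. While the odd moments are small, this skew forces a von Neumann entropy deficit to contract geometrically. The deficit starts at $\log d$, so $T=O(\log\log d)$ (Section 2). An explicit distribution attains this order (Section 4).

It remains to convert variance into gain with only a constant loss, in both directions. Section 3 does this for the algorithm, using the shifted-threshold rounding of [B+] with a new score. Sections 5 and 6 do it for hardness. Like [B+], we use the structure of near-optimal cuts and a union bound adapted to their deficit. In place of subsampling edges, we prescribe the whole neighbourhood of every vertex.

**Conventions.** The letters $c,C$ denote positive absolute constants that may change from line to line. Logarithms are natural. We assume $d$ is large, which suffices for Theorem 1 because $d$ is only an upper bound on the degree. The standard Gaussian density and distribution function are $\varphi$ and $\Phi$. As usual, we ignore exponentially small numerical errors in solving SDPs and sampling Gaussians.

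Write $\operatorname{sgn}=\sum_{t\text{ odd}}a_t\psi_t$ in the orthonormal Hermite basis. Then $\sum_ta_t^2x^t=\frac2\pi\arcsin x$, and $a_t^2\asymp t^{-3/2}$ for odd $t$. Standard facts from Fourier and Hermite analysis are in [OD].

## 2. Skew forces variance

A *degree-4 pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ on functions of degree at most 4 on a Boolean cube, with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}q^2\ge0$ whenever $\deg q\le2$. It satisfies Cauchy–Schwarz for vectors of polynomials of degree at most 2.

Consider at most $d$ variables $y_j\in\{\pm1\}$ with $r_j=\tilde{\mathbb E}y_j\in[0.6,0.8]$, and weights $w_j\ge0$ summing to 1. Define
$$\phi_j=\frac{r_j-y_j}{\sqrt{1-r_j^2}},\qquad A_{jk}=\tilde{\mathbb E}\phi_j\phi_k,\qquad m_t=\sum_{j,k}w_jw_kA_{jk}^t .$$
The Schur product theorem gives $m_t\ge0$. Direct calculation gives
$$\tilde{\mathbb E}\phi_j=0,\qquad \tilde{\mathbb E}\phi_j^2=1,\qquad \tilde{\mathbb E}\phi_j^3=\frac{2r_j}{\sqrt{1-r_j^2}}\ge1,\qquad -\tfrac12\le\phi_j\le3 .$$
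A nonnegative function of one or two bits is the square of a function of the same bits. Applying this to $9-\phi_j^2$ and to $(\phi_j+\frac12)(\phi_k+\frac12)$ gives
$$\tilde{\mathbb E}\,\phi_j^2q^2\le9\,\tilde{\mathbb E}q^2\quad(\deg q\le1),\qquad A_{jk}\ge-\tfrac14. \tag{1}$$

Set $\beta=1/576$, $L=\lceil\beta^{-1}\log\log d\rceil$ and $T=4L+1$.

**Theorem 3.** We have $\sum_{t\le T,\ t\text{ odd}}m_t\ge cT/d$. Consequently $\sum_{t\le T}a_t^2m_t\ge c\gamma$.

For $s\ge0$, let $M_s$ be the matrix with entries $\sqrt{w_jw_k}\,A_{jk}^s$. It is positive semidefinite with trace 1. Let $H_s\in[0,\log d]$ be the Shannon entropy of its eigenvalues. With $D=\operatorname{diag}(\phi_j)$, we have
$$M_{s+1}=\tilde{\mathbb E}[DM_sD],\qquad m_{2s+3}=\tilde{\mathbb E}\operatorname{tr}(M_{s+1}DM_{s+1}D). \tag{2}$$

**Lemma 4 (entropy growth).** For every positive $m\ge m_{2s+3}$,
$$H_{s+1}-H_s\ge\beta\big(\log(1/m)-H_s\big)-C .$$

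*Proof.* Take spectral decompositions $M_s=\sum_a\lambda_ae_ae_a^{\top}$ and $M_{s+1}=\sum_b\mu_bf_bf_b^{\top}$, and put
$$P_{ab}=\tilde{\mathbb E}\langle f_b,De_a\rangle^2 .$$
This matrix is doubly stochastic because $\tilde{\mathbb E}D^2=\mathrm{Id}$. By (2), $\mu_b=\sum_a\lambda_aP_{ab}$.

Draw $(a,b)$ with probability $\lambda_aP_{ab}$. Then $H_{s+1}-H_s=\mathbb E\log(\lambda_a/\mu_b)$, and $\mathbb E[\mu_b/\lambda_a]\le\sum_{a,b}P_{ab}\mu_b=1$. Since $\log_+x\le x$,
$$H_{s+1}-H_s\ge\mathbb E\log_+(\lambda_a/\mu_b)-1. \tag{3}$$

For $\lambda_a>0$, define the *level* of $a$ as $k(a)=\lfloor\log(\lambda_a/m)\rfloor$. Fix $k\ge0$. Let $\Pi$ project onto the span of the $f_b$ with $\mu_b\ge me^{3k/4}$, and let $\Pi'=\mathrm{Id}-\Pi$. Call an index $a$ of level $k$ *stuck* if
$$\Pr[\mu_b<me^{3k/4}\mid a]=\tilde{\mathbb E}|\Pi'De_a|^2\le\tfrac1{144}.$$
We show that the stuck indices have little mass.

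Let $a$ be stuck, and put $u=De_a$. The skew gives
$$\tilde{\mathbb E}\,u^{\top}Du=\sum_je_a(j)^2\,\tilde{\mathbb E}\phi_j^3\ge1 .$$
Also,
$$u^{\top}Du=u^{\top}\Pi D\Pi u+\langle\Pi'u,Du\rangle+\langle\Pi'u,D\Pi u\rangle .$$
By (1), both $\tilde{\mathbb E}|Du|^2$ and $\tilde{\mathbb E}|D\Pi u|^2$ are at most $9\,\tilde{\mathbb E}|u|^2=9$. By Cauchy–Schwarz, each of the last two terms has pseudo-expectation at most $3/12$. Hence $\tilde{\mathbb E}\,u^{\top}\Pi D\Pi u\ge\frac12$.

Let $N=\sum\lambda_ae_ae_a^{\top}$, summed over the stuck indices of level $k$, and let $\eta_k=\operatorname{tr}N$. Summing the last inequality with weights $\lambda_a$ gives
$$\frac{\eta_k}2\le\tilde{\mathbb E}\langle\Pi D\Pi,DND\rangle\le\Big(\tilde{\mathbb E}\|\Pi D\Pi\|_F^2\cdot\tilde{\mathbb E}\|DND\|_F^2\Big)^{1/2}.$$
To bound the two factors, use (2) and (1) respectively:
$$m\ge\sum_{b,b'}\mu_b\mu_{b'}\,\tilde{\mathbb E}\langle f_b,Df_{b'}\rangle^2\ge m^2e^{3k/2}\,\tilde{\mathbb E}\|\Pi D\Pi\|_F^2,$$
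$$\tilde{\mathbb E}\|DND\|_F^2=\sum_{j,l}N_{jl}^2\,\tilde{\mathbb E}\phi_j^2\phi_l^2\le9\|N\|_F^2\le9me^{k+1}\eta_k .$$
It follows that $\eta_k\le36e^{1-k/2}$.

If $a$ has level $k\ge0$ and is not stuck, then $\lambda_a/\mu_b\ge e^{k/4}$ with conditional probability at least $1/144$. So $\mathbb E[\log_+(\lambda_a/\mu_b)\mid a]\ge\beta k$. Therefore
$$\mathbb E\log_+(\lambda_a/\mu_b)\ge\beta\Big(\mathbb E\,k(a)-\sum_{k\ge0}k\eta_k\Big)\ge\beta\big(\log(1/m)-H_s\big)-C .$$
Combine this with (3). ∎

*Proof of Theorem 3.* Lemma 4 forces $m_{2s+3}>0$, since otherwise we could let $m\to0$. Put $\Delta_s=\log d-H_s\in[0,\log d]$. Taking $m=m_{2s+3}$ gives
$$\Delta_{s+1}\le(1-\beta)\Delta_s+\beta\log(d\,m_{2s+3})+C\le(1-\beta)\Delta_s+C'd\,m_{2s+3}-1$$
for an absolute constant $C'$.

Let $\omega_s=\min\{1,(1-\beta)^{L-s}\}$. Then $(1-\beta)\omega_{s+1}\le\omega_s$ and $\omega_0\Delta_0\le1$. Multiplying by $\omega_{s+1}$ gives
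$$\omega_{s+1}\Delta_{s+1}\le\omega_s\Delta_s+C'd\,m_{2s+3}-\omega_{s+1}.$$
Summing over $0\le s<2L$ yields
$$0\le1+C'd\sum_{s<2L}m_{2s+3}-(L+1).$$
This proves the first claim. The second follows because $a_t^2\ge cT^{-3/2}$ for odd $t\le T$. ∎

*Remark (not used below).* Triangle inequalities on a neighbourhood do not imply Theorem 3. Let $d=2^k$ and $n=Ck$. Choose random $c_1,\dots,c_n\in\mathbb F_2^k$, and set $u_j=n^{-1/2}((-1)^{\langle j,c_l\rangle})_{l\le n}$ for $j\in\mathbb F_2^k$. With high probability, distinct $u_j$ have inner products in $[-0.1,0.1]$, and any $ck$ of the $c_l$ are linearly independent. For a unit vector $v$ orthogonal to all $u_j$, the vectors $v$ and $\rho_*v+\sqrt{1-\rho_*^2}\,u_j$ then satisfy all triangle inequalities. Take $A$ to be the Gram matrix of the $u_j$, with uniform weights. Its odd moments vanish up to order $ck$, and every odd moment has expectation $1/d$. So some choice has $\sum_ta_t^2m_t=O(1/(d\sqrt{\log d}))$.

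## 3. The algorithm

Find a degree-4 pseudo-expectation in the variables $x_i$ that maximizes the objective. Its value $\mathrm{SoS}$ satisfies $\mathrm{SoS}\ge\mathrm{OPT}\ge W/2$, where $W$ is the total weight. Choose unit vectors with $\langle v_i,v_j\rangle=\tilde{\mathbb E}x_ix_j$, and put $r_{ij}=b_{ij}\langle v_i,v_j\rangle$. Call a constraint *tight* if $r_{ij}\in[0.6,0.8]$. Let $W_i$ be the weight of the tight constraints at $i$.

Draw a standard Gaussian vector $g$ and put $g_i=\langle g,v_i\rangle$. For the tight constraints at $i$, define
$$u_{ij}=\frac{b_{ij}v_j-r_{ij}v_i}{\sqrt{1-r_{ij}^2}},\qquad h_{ij}=\langle g,u_{ij}\rangle,\qquad Z_i=\sum_j\frac{w_{ij}}{W_i}\operatorname{sgn}h_{ij}.$$
The $u_{ij}$ are unit vectors orthogonal to $v_i$, so $(h_{ij})_j$ is independent of $g_i$. We call $Z_i$ the *vote* at $i$.

Fix $i$ with $W_i>0$, drop it from the notation, and write $w_j=w_{ij}/W_i$. Put $y_j=b_{ij}x_ix_j$. A product of at most two of the $y_j$ has degree at most 2 in $x$, and a product of at most four has degree at most 4. So Section 2 applies to the $y_j$. Its matrix is $A_{jk}=\langle u_j,u_k\rangle$, and $\mathbb EZ^2=\sum_ta_t^2m_t$.

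**Lemma 5 (the score).** There is an efficiently computable function $Y$ of $(h_j)_j$ with $\mathbb EY^2\le\gamma$ and $\mathbb EYZ\ge c\gamma$, such that for all $0<\theta\le1$,
$$\sum_jw_j\,\mathbb E\big[|Y|\,\mathbf 1\{|h_j|\le3\theta|Y|\}\big]\le C\theta\gamma. \tag{4}$$

*Proof.* If $\mathbb EZ^2\ge\sqrt\gamma$, take $Y=\sqrt\gamma Z$. Then $\mathbb EYZ\ge\gamma$, and the other two claims follow from $|Y|\le\sqrt\gamma$. Assume from now on that $\mathbb EZ^2<\sqrt\gamma$.

*Clusters are light.* Suppose that $A_{jk}\ge\frac12$ for all $j,k$ in a set $J$. For odd $t$, (1) gives
$$2^{-t}w(J)^2-4^{-t}\le m_t\le\mathbb EZ^2/a_t^2\le Ct^{3/2}d^{-1/2}.$$
Choosing $2^t\asymp d^{1/4}$ yields
$$w(J)\le d^{-1/10}. \tag{5}$$

*Definition of $Y$.* Let $Q=\sum_jw_j\sum_{t\le T}a_t\psi_t(h_j)$. By Theorem 3,
$$V:=\mathbb EQ^2=\mathbb EQZ=\sum_{t\le T}a_t^2m_t\ge c\gamma .$$
Put $P=\sqrt{\gamma/V}\,Q$, so that $\mathbb EP^2=\gamma$ and $\mathbb EPZ\ge c\gamma$. Let $Y$ be $P$ clipped to $[-\kappa,\kappa]$, where $\kappa=d^{-0.49}$.

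The polynomial $P(g)$ has degree at most $T=O(\log\log d)$. Gaussian hypercontractivity gives $\|P\|_{300}\le299^{T/2}\sqrt\gamma=d^{-1/2+o(1)}$. Hence
$$\mathbb E|P-Y|\le\kappa^{-299}\,\mathbb E|P|^{300}\le d^{-2}.$$
This proves the first two claims.

*Exceptional neighbours.* The matrix $\mathbb E[\nabla P\,\nabla P^{\top}]$ has trace at most $T\gamma$. Let $\mathcal H$ be the span of its eigenvectors with eigenvalue above $\gamma$. Then $\dim\mathcal H\le T$, and $\mathbb E(\partial_eP)^2\le\gamma$ for every unit vector $e\perp\mathcal H$.

Call $j$ *exceptional* if $u_j$ is within distance $\frac14$ of $\mathcal H$. Cover the unit ball of $\mathcal H$ by $9^T$ balls of radius $\frac14$. Every exceptional $u_j$ is within $\frac12$ of a centre. Two unit vectors within $\frac12$ of the same centre have inner product at least $\frac12$. So by (5) the exceptional indices have weight at most $9^Td^{-1/10}$. Their total contribution to (4) is at most
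$$9^Td^{-1/10}\cdot3\theta\kappa^2\le\theta\gamma .$$

*Other neighbours.* Let $e$ be the normalized component of $u_j$ orthogonal to $\mathcal H$. Write $g=g'+te$ with $g'\perp e$. Then $h_j=\sigma(t-t_0)$, where $\sigma\ge\frac14$ and $t_0$ depends only on $g'$.

Put $F(t)=P(g'+te)\sqrt{\varphi(t)}$ and $S=\sup_tF(t)^2$. Integration by parts gives
$$\int F'^2\,dt=\int\Big((\partial_eP)^2+\tfrac12P^2-\tfrac{t^2}4P^2\Big)\varphi\,dt .$$
Since $S\le\int(F^2+F'^2)\,dt$, we get $\mathbb E_{g'}S\le3\gamma$.

Given $g'$, the $j$-th expectation in (4) is at most
$$\int|Y|\,\mathbf 1\{|t-t_0|\le12\theta|Y|\}\,\varphi(t)\,dt .$$
The integrand is supported on $|t-t_0|\le12\theta\kappa$. If $|t_0|\le1/\kappa$, then $\varphi(t)\asymp\varphi(t_0)$ on this interval. So $|Y|\le C\sqrt{S/\varphi(t_0)}$ there, and the integral is at most $C\theta S$. If $|t_0|>1/\kappa$, the integral is at most $24\theta\kappa^2\varphi(1/(2\kappa))\le\theta\gamma$. Averaging over $g'$ proves (4). ∎

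*Proof of Theorem 1.* Let $Y_i$ be the score at $i$, with $Y_i=0$ if $W_i=0$. For a small absolute constant $\theta$, output
$$x_i'=\operatorname{sgn}(g_i+\theta Y_i).$$
Let $x_i^0=\operatorname{sgn}g_i$ and $\delta_i=x_i'-x_i^0$. The assignment $x^0$ satisfies the constraint $ij$ with probability $\mathrm{gw}(r_{ij})\ge\alpha\,\mathrm{sdp}(r_{ij})$.

*Tight constraints.* Define the event
$$\mathcal E_{ij}=\{|g_i|\le\theta|Y_i|,\ |h_{ij}|\le3\theta|Y_i|\}.$$
Suppose that $\delta_i\ne0$ and $\mathcal E_{ij}$ fails. Then $|h_{ij}|>3|g_i|$. Since
$$b_{ij}g_j=r_{ij}g_i+\sqrt{1-r_{ij}^2}\,h_{ij}$$
and $r_{ij}\le0.8$, we have $b_{ij}x_j^0=\operatorname{sgn}h_{ij}$ and $|g_j|>|g_i|$. Thus outside $\mathcal E_{ij}\cup\mathcal E_{ji}$ at most one endpoint changes, and
$$b_{ij}(x_i'x_j'-x_i^0x_j^0)=\delta_i\operatorname{sgn}h_{ij}+\delta_j\operatorname{sgn}h_{ji}.$$
The expected gain on the tight constraints is therefore at least
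$$\frac12\sum_iW_i\,\mathbb E\delta_iZ_i-C\sum_i\sum_{j:\,ij\text{ tight}}w_{ij}\Pr\mathcal E_{ij}.$$

Integrating over $g_i$ and applying (4) bounds the inner sum by $C\theta^2\gamma W_i$. Also,
$$\mathbb E\delta_iZ_i=\mathbb E\big[(2\Phi(\theta Y_i)-1)Z_i\big]\ge\sqrt{2/\pi}\,\theta\,\mathbb EY_iZ_i-C\theta^2\,\mathbb EY_i^2 .$$
So the gain is at least $c\theta\gamma-C\theta^2\gamma$ times the total tight weight.

*Other constraints.* There is $c_1>0$ such that
$$\mathrm{gw}(r)\ge\alpha\,\mathrm{sdp}(r)+c_1\sqrt{\mathrm{sdp}(r)}\qquad\text{for }r\notin[0.6,0.8].$$
This follows from the uniqueness of $\rho_*$, compactness, and $\mathrm{gw}(r)\sim\frac2\pi\sqrt{\mathrm{sdp}(r)}$ as $r\to-1$.

Each variable changes with probability at most $\theta\,\mathbb E|Y_i|\le\theta\sqrt\gamma$. If $c_1\sqrt{\mathrm{sdp}(r_{ij})}\ge4\theta\sqrt\gamma$, the constraint is therefore satisfied with probability at least $(\alpha+c_1/2)\,\mathrm{sdp}(r_{ij})$. Otherwise $\mathrm{sdp}(r_{ij})\le C\theta^2\gamma$. In both cases the probability is at least $(\alpha+c_1/2)\,\mathrm{sdp}(r_{ij})-C\theta^2\gamma$.

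In total, the expected value is at least $(\alpha+c\theta\gamma)\,\mathrm{SoS}-C\theta^2\gamma W$. Since $W\le2\,\mathrm{SoS}$, a small enough constant $\theta$ proves the theorem. ∎

## 4. Neighbourhoods with small variance

The next lemma shows that Theorem 3 is sharp, even for true distributions.

**Lemma 6.** Let $p\in[0.15,0.2]$ be rational, let $q\ge2$, and let $B=2^q$. There is a distribution on $z\in\{0,1\}^B$, with rational probabilities and $\mathbb Ez_j=p$ for all $j$, whose correlation matrix satisfies
$$\frac1{B^2}\sum_{j,k}\arcsin A_{jk}\le\frac C{B\sqrt{\log q}} .$$

*Proof.* Take independent $X_0,\dots,X_q\in[0,1]$, where $X_0$ is uniform and the others have density $6x(1-x)$. For $j\in\{0,1\}^q$, set
$$z_j=\mathbf 1\Big\{\Big(X_0+\sum_{l=1}^qj_lX_l\Big)\bmod1\in[0,p)\Big\}.$$
Each $z_j$ has mean $p$. The joint probabilities are finite sums of integrals of rational polynomials over rational polytopes, so they are rational.

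For an integer $n\ne0$, we have $\mathbb Ee^{2\pi inX_1}=-\eta_n$, where $\eta_n=3/(\pi^2n^2)$. Expanding the indicator of $[0,p)$ in a Fourier series gives
$$A_{jk}=\sum_{n\ne0}\omega_n(-\eta_n)^{|j\oplus k|},\qquad \omega_n=\frac{\sin^2(\pi np)}{\pi^2n^2p(1-p)} .$$
Here $|j\oplus k|$ is the Hamming distance. The $\omega_n$ sum to 1, and $\sum_n\omega_n\log(1/\eta_n)\le C$.

Let $t$ be odd, and draw $n_1,\dots,n_t$ independently from $\omega$. The binomial theorem gives
$$\sum_kA_{jk}^t=\mathbb E\,(1-\eta_{n_1}\cdots\eta_{n_t})^q\le e^{-\sqrt q}+\Pr\Big[\sum_{l\le t}\log(1/\eta_{n_l})>\tfrac12\log q\Big].$$
By Markov's inequality this is at most $Ct/\log q$. The sum is also at most 1. Hence
$$\sum_k\arcsin A_{jk}\le C\sum_{t\ge1}t^{-3/2}\min\{1,t/\log q\}\le\frac C{\sqrt{\log q}} .\qquad∎$$

## 5. Near-optimal cuts of the cube

Fix a rational $\rho$ with $|\rho-\rho_*|\le d^{-2}$, so that $\rho\in[0.6,0.7]$. For $f:\{\pm1\}^R\to[-1,1]$, put
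$$\operatorname{cut}(f)=\tfrac12-\tfrac12\operatorname{Stab}_{-\rho}(f),$$
where $\operatorname{Stab}_r(f)=\mathbb Ef(x)f(y)$ for $r$-correlated inputs. Let $\mathbf W_1(f)$ be the sum of the squares of the degree-1 coefficients. We use the same notation in Gaussian space.

Define $I(y)=\varphi\big(\Phi^{-1}(\frac{1+y}2)\big)$ on $[-1,1]$. This function is continuous, even and concave. It satisfies
$$I(y)\asymp u\sqrt{\log(1/u)},\qquad u=\tfrac{1-|y|}2. \tag{6}$$

We use three known results.

* **Invariance** [MOO]. Fix $\varepsilon>0$. Suppose $f:\{\pm1\}^R\to[-1,1]$ has all low-degree influences $\operatorname{Inf}_i^{\le k}(f)\le\tau$. Let $Q$ be the multilinear polynomial of the smoothed function $T_{1-\varepsilon}f$. As $k\to\infty$ and $\tau\to0$, the Lévy distance between the laws of $Q$ on uniform bits and on Gaussians tends to 0. The Gaussian $L^2$ distance from $Q$ to its clipping to $[-1,1]$ also tends to 0. Both limits are uniform in $f$ and $R$.

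* **Borell's inequality with Eldan's deficit bound** [Bor; Eld, Theorem 2]. Let $\chi:\mathbb R^n\to\{\pm1\}$ have Gaussian mean 0, and put $\epsilon=\frac14\big(\frac2\pi-\mathbf W_1(\chi)\big)\ge0$. Then
$$\tfrac2\pi\arcsin\rho-\operatorname{Stab}_\rho(\chi)\ge c\,\epsilon/\log(1/\epsilon)\ge0 .$$
Eldan's hypothesis $\epsilon<e^{-1/\rho}$ holds automatically here, since $\epsilon\le1/(2\pi)$ and $\rho\ge0.6$.

* **Hypercontractivity** [OD]. For $(-\rho)$-correlated $x,y\in\{\pm1\}^R$ and $[0,2]$-valued $F,G$,
$$\mathbb EF(x)G(y)\le\|F\|_{1.7}\|G\|_{1.7}\le C(\mathbb EF\cdot\mathbb EG)^{1/1.7}. \tag{7}$$

Part (b) of the next lemma is a robust inverse Majority Is Stablest theorem, of the kind used in [B+]. Part (a) must have no logarithmic loss. For it we use the epigraph construction behind the functional form of Borell's inequality [MN].

**Lemma 7.** For every $0<\eta\le0.1$ there are $k,\tau$ with the following property. Let $R\ge\eta^{-2}$, and let $f:\{\pm1\}^R\to[-1,1]$ satisfy $\max_i\operatorname{Inf}_i^{\le k}(f)\le\tau$. Then
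$$\delta:=\mathrm{gw}(\rho)+2\eta-\operatorname{cut}(f)\in[\eta,1],$$
and:

(a) $\mathbb EI(f)\le C\delta^{1/2}$.

(b) There is a linear form $\ell(x)=\sum_i\ell_ix_i$ with $\sum_i\ell_i^2=1$ and $\max_i|\ell_i|\le\eta$, such that $h=\operatorname{sgn}\ell$ satisfies
$$\mathbb E\,|\ell|\,|f-h|\le C\delta^{0.98},\qquad \mathbb E|f-h|\le C\delta^{0.49}.$$

*Proof.* Let $f_o$ be the odd part of $f$. It has the same linear part as $f$, and its influences are no larger. We have $\operatorname{Stab}_\rho(f_o)\ge2\operatorname{cut}(f)-1$. Since $I$ is even and concave,
$$\mathbb EI(f)\le\mathbb EI(f_o)\le\mathbb EI(T_{1-\varepsilon}f_o).$$
Choose $\varepsilon$ small in terms of $\eta$, and then choose $k,\tau$. By invariance, clipping the polynomial $T_{1-\varepsilon}f_o$ gives an odd function $F:\mathbb R^R\to[-1,1]$ with
$$\operatorname{Stab}_\rho(F)\ge\tfrac2\pi\arcsin\rho-2\delta+3\eta,\qquad |\mathbf W_1(F)-\mathbf W_1(f)|\le\eta,\qquad \mathbb EI(F)\ge\mathbb EI(f)-\eta .$$

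On $\mathbb R^{R+1}$, define
$$\chi(x,t)=\operatorname{sgn}\Big(\Phi^{-1}\big(\tfrac{1+F(x)}2\big)-t\Big).$$
Then $\mathbb E_t\chi=F(x)$ and $\mathbb E_t[t\chi]=-2I(F(x))$. So $\chi$ has mean 0, and its Hermite expansion gives
$$\operatorname{Stab}_\rho(\chi)\ge\operatorname{Stab}_\rho(F)+4\rho(\mathbb EI(F))^2,\qquad \mathbf W_1(\chi)=\mathbf W_1(F)+4(\mathbb EI(F))^2 .$$
Borell's inequality now gives $4\rho(\mathbb EI(F))^2\le2\delta-3\eta$. This proves $\delta\ge\eta$ and (a). The bound $\delta\le1$ holds because $\mathrm{gw}(\rho)<0.75$.

The stability deficit of $\chi$ is at most $2\delta$. By Eldan's bound, $\mathbf W_1(\chi)\ge\frac2\pi-C\delta^{0.98}$, and hence $\mathbf W_1(f)\ge\frac2\pi-C\delta^{0.98}$.

If $\mathbf W_1(f)<\frac14$, then $\delta\ge c$, and (b) holds with $\ell=R^{-1/2}\sum_ix_i$. Otherwise let $\ell$ be the normalized linear part of $f$. Its coefficients are at most $2\sqrt\tau$ in absolute value, which we may assume is at most $\eta$. The Berry–Esseen theorem, in its $L^1$ and uniform forms, gives $\mathbb E|\ell|\le\sqrt{2/\pi}+C\eta$ and $\Pr[|\ell|\le t]\le t+C\eta$. Therefore
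$$\mathbb E\,|\ell|\,|f-h|=\mathbb E|\ell|-\sqrt{\mathbf W_1(f)}\le C\delta^{0.98}.$$
Splitting according to whether $|\ell|\le\delta^{0.49}$ gives the second bound. ∎

## 6. Proof of Theorem 2

### The reduction

Let $B=2^q$ be the largest power of two not exceeding $d^{0.01}$, and let $K=\lfloor d/B\rfloor$. Then
$$K\ge\tfrac12d^{0.99},\qquad \frac1{KB\sqrt{\log q}}\le C\gamma .$$
Fix the distribution of Lemma 6 with $p=(1-\rho)/2$. Next choose $\eta\le\gamma$ sufficiently small in terms of $d$, and take $k,\tau$ from Lemma 7.

We start from a unique game in the standard biregular form. It has sides $V,U$, label set $[R]$, and bijections $\pi_{vw}$ from the labels of $w\in U$ to the labels of $v\in V$. Its value is either at least $1-\eta$ or at most $\zeta$, where $\zeta$ is sufficiently small in terms of $\eta,k,\tau$. We may assume $R\ge\eta^{-2}$. Put $\Omega=U\times\{\pm1\}^R$.

A random **block** is generated as follows.

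1. Choose $v\in V$ and $x\in\{\pm1\}^R$ uniformly.
2. Choose independent random neighbours $w_0,\dots,w_B$ of $v$.
3. For each $i\in[R]$, draw an independent copy $z^i$ of the distribution in Lemma 6. Put $y_i^j=-x_i(1-2z_j^i)$ for $1\le j\le B$.
4. The *root* is $a=(w_0,x\circ\pi_{vw_0})$. The *leaves* are $b_j=(w_j,y^j\circ\pi_{vw_j})$.

Each pair $(x,y^j)$ is $(-\rho)$-correlated. So all pairs $(a,b_j)$ have the same law $\mu$, which is the edge distribution of [KKMO]. It is symmetric and has uniform marginals.

A random **star** consists of a uniform $a\in\Omega$ and $K$ independent blocks conditioned to have root $a$. The probabilities of stars have a common denominator of polynomial size.

Create $n$ vertices and label them by stars, so that each star occurs with frequency *exactly* equal to its probability. Choose $n\ge|\Omega|^2$ polynomially large, so that each possible star occurs at least $|\Omega|$ times. Give a vertex with root $a$ one half-edge of *type* $(a,b)$ for each of its $KB$ leaves $b$. With $N=nKB/2$, there are exactly $2N\mu(a,b)$ half-edges of type $(a,b)$.

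For each unordered pair $a\ne b$ independently, match the half-edges of type $(a,b)$ to those of type $(b,a)$ uniformly at random. Discard the types $(a,a)$. This gives a loopless multigraph of degree at most $d$.

Finally, delete repeated edges. Two given half-edges at a vertex lead to the same vertex with probability at most $d/(|\Omega|-1)$. So with high probability only $o(N)$ edges are deleted, as the size of the game grows.

**Completeness.** Suppose a labelling $\Lambda$ has value at least $1-\eta$. Put each vertex with root $(w,x)$ on side $x_{\Lambda(w)}$. This cuts at least $(\mathrm{sdp}(\rho)-2\eta-o(1))N$ edges.

### Soundness

Assume the game has value at most $\zeta$. It suffices to bound the cuts of the multigraph. Fix a $\pm1$ assignment $\chi$ to its vertices.

Consider a uniformly random vertex and a uniformly random half-edge at it, including the discarded half-edges. Its type $(a,b)$ has law $\mu$. Define
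$$f(a)=\mathbb E[\chi\mid a],\qquad \xi(a,b)=\mathbb E[\chi\mid a,b]-f(a).$$
Call a vertex with root $a$ a *minority* vertex if $\chi\ne\operatorname{sgn}f(a)$ there. Let $u(a)=(1-|f(a)|)/2$ and $u(a,b)$ be the probabilities of being a minority vertex given $a$ and given $(a,b)$. Then $|u(a,b)-u(a)|=|\xi(a,b)|/2$. None of these quantities depends on the matchings.

The expected number of cut edges, divided by $N$, is at most
$$\tfrac12-\tfrac12\,\mathbb E\big[(f(a)+\xi(a,b))(f(b)+\xi(b,a))\big].$$
By the symmetry of $\mu$, this is at most
$$\Big(\tfrac12-\tfrac12\mathbb Ef(a)f(b)\Big)+\mathbb E\xi^2+\big|\mathbb E\,\xi(a,b)f(b)\big|. \tag{8}$$
We bound these three terms, and then the fluctuation caused by the matchings.

**Step 1: the first term.** Put $f_v(x)=\mathbb E_{w\sim v}f(w,x\circ\pi_{vw})$. The first term of (8) equals $\mathbb E_v\operatorname{cut}(f_v)$.

The influence decoding of [KKMO] shows that, for small enough $\zeta$ and every $f:\Omega\to[-1,1]$, at most an $\eta$ fraction of the $v$ have $\max_i\operatorname{Inf}_i^{\le k}(f_v)>\tau$. For these $v$, set $\delta_v=1$, $\ell_v=R^{-1/2}\sum_ix_i$ and $h_v=\operatorname{sgn}\ell_v$. For all other $v$, take $\delta_v,\ell_v,h_v$ from Lemma 7. Conclusions (a) and (b) then hold for every $v$. With $\delta=\mathbb E_v\delta_v\in[\eta,1]$, we have
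$$\tfrac12-\tfrac12\mathbb Ef(a)f(b)\le\mathrm{gw}(\rho)+4\eta-\delta. \tag{9}$$

In a random block, concavity gives
$$\mathbb E[I(f(a))\mid v,x]\le I(f_v(x)). \tag{10}$$
By (6), $u(a)\le C\,I(f(a))$. Let $H$ denote binary entropy, and note that $H(u)\le Cu^{0.98}$. Lemma 7(a) and Jensen's inequality give
$$\mathbb EI(f(a))\le C\delta^{1/2},\qquad \mathbb Eu(a)\le C\delta^{1/2},\qquad \mathbb EH(u(a))\le C\delta^{0.49}. \tag{11}$$
Given $v,x,y^j$, the root and the $j$-th leaf are independent. So (10), its analogue for a leaf, and (7) give
$$\mathbb E\,u(a)u(b)\le C\,\mathbb E\big[I(f_v(x))I(f_v(y^1))\big]\le C\,\mathbb E_v\delta_v^{1/1.7}\le C\delta^{0.58}. \tag{12}$$

**Step 2: the second term.** Given $a$, the $K$ blocks of a star are independent. So the variables $\mathbb E[\chi-f(a)\mid a,\text{block }l]$, for $l\le K$, are projections of $\chi-f(a)$ onto mutually orthogonal subspaces. Their squared norms sum to at most $\mathbb E[1-f(a)^2]\le4\,\mathbb Eu(a)$. The leaf $b$ comes from a uniformly random block, so Jensen's inequality gives
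$$\mathbb E\xi^2\le4\,\mathbb Eu(a)/K\le C\delta^{1/2}/K. \tag{13}$$

**Step 3: the third term.** This step uses Lemma 6. For a block, let $Y\in[-1,1]$ be the average of $f$ over its leaves, and put $\sigma(a)^2=\mathbb E[Y^2\mid a]$. For a star, let $\bar Y$ be the average of $Y-\mathbb E[Y\mid a]$ over its $K$ blocks. Then
$$\big|\mathbb E\,\xi(a,b)f(b)\big|=|\mathbb E\chi\bar Y|\le2\,\mathbb E_a\Big[u(a)\,\big|\mathbb E[\bar Y\mid a,\text{minority}]\big|\Big].$$
Since $e^t\le1+t+t^2$ for $|t|\le1$, independence gives
$$\mathbb E[e^{\lambda K\bar Y}\mid a]\le e^{\lambda^2K\sigma(a)^2}\qquad(|\lambda|\le1).$$
Conditioning on the minority event and applying Jensen's inequality, we get
$$\lambda K\,\mathbb E[\bar Y\mid a,\text{minority}]\le\log(1/u(a))+\lambda^2K\sigma(a)^2 .$$
Optimizing over $\lambda\in[-1,1]$ gives
$$\big|\mathbb E[\bar Y\mid a,\text{minority}]\big|\le2\sigma(a)\sqrt{\frac{\log(1/u(a))}K}+\frac{2\log(1/u(a))}K .$$
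By (6), Cauchy–Schwarz and (11), it follows that
$$\big|\mathbb E\,\xi(a,b)f(b)\big|\le\frac C{\sqrt K}\Big(\delta^{1/2}\,\mathbb E\big[I(f(a))Y^2\big]\Big)^{1/2}+\frac{C\delta^{0.49}}K. \tag{14}$$
The remaining expectation is over one random block.

Condition on $v,x$, and put $Y'=\frac1B\sum_jh_v(y^j)$. We have
$$\ell_v(y^j)=-\rho\,\ell_v(x)+\sqrt{1-\rho^2}\,G_j,\qquad G_j=\sum_i\ell_{v,i}\,x_i\,\frac{z_j^i-p}{\sqrt{p(1-p)}} .$$
The coefficients $\ell_{v,i}x_i$ form a unit vector with entries at most $\eta$ in absolute value. By the Lindeberg central limit theorem, $(G_j)_j$ converges in law as $\eta\to0$, uniformly over such vectors. The limit is Gaussian with the covariance $A$ of Lemma 6. So for small enough $\eta$,
$$\mathbb E\Big(\frac1B\sum_j\operatorname{sgn}G_j\Big)^2\le\frac C{B\sqrt{\log q}} .$$
Moreover, $h_v(y^j)\ne\operatorname{sgn}G_j$ requires $|G_j|\le|\ell_v(x)|$. By Berry–Esseen this has probability at most $|\ell_v(x)|+C\eta$.

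Next, $Y^2\le Y'^2+2|Y-Y'|$. For $h=\pm1$, the quantity $|f-h|=1-fh$ is affine in $f\in[-1,1]$, so we may average over the $w_j$. We obtain
$$\mathbb E[Y^2\mid v,x]\le\frac C{B\sqrt{\log q}}+C\min\{1,|\ell_v(x)|\}+2\,\mathbb E\big[|f_v-h_v|(y^1)\,\big|\,v,x\big]. \tag{15}$$

Given $v,x$, the root is independent of $Y$. By (10), we can therefore bound $\mathbb E[I(f(a))Y^2]$ by multiplying (15) by $I(f_v(x))$ and averaging. For the middle term of (15), (6) gives $I(f_v)\le C|f_v-h_v|^{0.9}$. Hence, by Lemma 7(b),
$$\mathbb E_x\big[I(f_v)\min\{1,|\ell_v|\}\big]\le C\big(\mathbb E_x|\ell_v|\,|f_v-h_v|\big)^{0.9}\le C\delta_v^{0.88}.$$
For the last term, (7) and Lemma 7 give
$$\mathbb E\big[I(f_v(x))\,|f_v-h_v|(y^1)\,\big|\,v\big]\le C\delta_v^{0.99/1.7}\le C\delta_v^{0.58}.$$
Averaging over $v$ gives
$$\mathbb E\big[I(f(a))Y^2\big]\le\frac{C\delta^{1/2}}{B\sqrt{\log q}}+C\delta^{0.58}.$$
Substituting into (14),
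$$\big|\mathbb E\,\xi(a,b)f(b)\big|\le C\sqrt{\gamma\delta}+C\delta^{0.54}K^{-1/2}+C\delta^{0.49}K^{-1}. \tag{16}$$

**Step 4: the random matchings.** Let $X_{ab}$ count the edges in the matching for $\{a,b\}$ that join two minority vertices. The number of cut edges in this matching is an affine function of $X_{ab}$ with slope $\pm2$. The $X_{ab}$ are independent hypergeometric variables. Their means sum to at most $N\nu$, where $\nu=\mathbb E\,u(a,b)u(b,a)$. By (11)–(13),
$$\nu\le\mathbb E\,u(a)u(b)+\|u(a)\|_2\|\xi\|_2+\|\xi\|_2^2\le C\delta^{0.58}+C\delta^{1/2}K^{-1/2}.$$

The moment generating function of a hypergeometric variable is at most that of the corresponding binomial [Hoe, Theorem 4]. So $\mathbb Ee^{\lambda(X_{ab}-\mathbb EX_{ab})}\le e^{\lambda^2\mathbb EX_{ab}}$ for $|\lambda|\le1$. It follows that the size of the cut exceeds its mean by more than $4\sqrt{N\nu t}+4t$ with probability at most $e^{-t}$.

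There are at most $(n+1)^{|\Omega|}$ possible functions $f$. Each arises from at most $\exp(n\,\mathbb EH(u(a)))$ assignments $\chi$. For each $\chi$, take
$$t=n\,\mathbb EH(u(a))+\eta n\le Cn\delta^{0.49}.$$
The total failure probability is at most $(n+1)^{|\Omega|}e^{-\eta n}=o(1)$. So with high probability, simultaneously for all $\chi$, the excess divided by $N$ is at most
$$C\sqrt{\nu\delta^{0.49}/K}+C\delta^{0.49}/K\le C\delta^{0.53}K^{-1/2}+C\delta^{0.49}K^{-3/4}. \tag{17}$$

**Conclusion.** Combine (8), (9), (13), (16) and (17). With high probability, the size of every cut, divided by $N$, is at most
$$\mathrm{gw}(\rho)+4\eta-\delta+C\sqrt{\gamma\delta}+C\delta^{0.53}K^{-1/2}+C\delta^{0.49}K^{-3/4}$$
for some $\delta\in[0,1]$. By Young's inequality, the last three terms sum to at most
$$\delta+C\gamma+CK^{-1/0.94}+CK^{-0.75/0.51}.$$
Since $K\ge\frac12d^{0.99}$, both powers of $K$ are $O(d^{-1.05})=o(\gamma)$. So every cut has at most $(\mathrm{gw}(\rho)+C\gamma)N$ edges.

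The ratio of soundness to completeness is therefore at most
$$\frac{\mathrm{gw}(\rho)+C\gamma}{\mathrm{sdp}(\rho)-3\gamma}\le\alpha+O(\gamma).$$
This proves Theorem 2. ∎
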